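# Degenerate multi-phase Cahn–Hilliard problem: Relative energy and convergence to surface diffusion with triple junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Cahn–Hilliard system for $N\ge3$ components whose mobility matrix vanishes in the pure phases, at or near the deep quench limit. Formal asymptotics of Garcke and Novick-Cohen predict that thin interfaces move by surface diffusion and are coupled at triple junctions by Young's law, continuity of the chemical potentials, and balance of fluxes. We prove this for all energy-dissipating weak solutions with well-prepared data, as long as the limiting interfaces are smooth and stay away from the boundary. The result covers three phases in the plane with arbitrary junction angles, and any number of phases with equal surface tensions in every dimension. The proof uses a relative energy.

## 1. Introduction

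### Aim of the paper

This paper treats the sharp-interface limit of a model for an alloy in which mass moves only inside the interfacial layers. Let $\Omega\subset\mathbb R^d$ be a smooth bounded domain and $N\ge3$. The concentration vector $u$ takes values in the simplex $\mathbb G=\{u\in\mathbb R^N;\ u_k\ge0,\ \sum_ku_k=1\}$, whose vertices $e_k$ are the pure phases. It solves

$$
\begin{cases}
\varepsilon\,\partial_tu_i=\operatorname{div}\sum_jM_{ij}(u)\nabla\mu_j,\qquad M_{ij}(u)=u_i\delta_{ij}-u_iu_j,\\[2pt]
\mu_j=c_j\Big(-\varepsilon\Delta u_j+\dfrac{1-2u_j}{2\varepsilon}\Big)+\dfrac\tau\varepsilon\ln u_j,
\end{cases}\tag{1.1}
$$

with Neumann and no-flux boundary conditions. Here $\varepsilon>0$ is the interface width, the $c_j>0$ are fixed weights, and $\tau\ge0$ is the temperature. The case $\tau=0$ is the deep quench limit.

For systems of this type, Garcke and Novick-Cohen [15] formally derived the following limit as $\varepsilon\to0$. Set
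$$\gamma=\pi/8,\qquad c_{ij}=c_i+c_j,\qquad \sigma_{ij}=\gamma c_{ij}.$$
Let $\Gamma_{ij}$ be the interface between phases $i$ and $j$, with unit normal $\nu_{ij}$ pointing into phase $i$. Let $V_{ij}$ be its velocity in this direction and $H_{ij}=-\operatorname{div}_\Gamma\nu_{ij}$. Then

$$V_{ij}=-\gamma\sigma_{ij}\Delta_\Gamma H_{ij}\quad\text{on }\Gamma_{ij}.\tag{1.2}$$

Where phases $i,j,k$ meet, with $\mathbf t_{ij}$ the inner unit conormal of $\Gamma_{ij}$,

$$
\begin{cases}
\sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}=0,\\
\sigma_{ij}H_{ij}+\sigma_{jk}H_{jk}+\sigma_{ki}H_{ki}=0,\\
\sigma_{ij}\partial_{\mathb	t_{ij}}H_{ij}=\sigma_{jk}\partial_{\mathbf t_{jk}}H_{jk}=\sigma_{ki}\partial_{\mathbf t_{ki}}H_{ki}.
\end{cases}\tag{1.3}
$$

We justify this limit in Theorem 5.2. We allow $\tau=0$ or, more generally, $\tau|\ln\varepsilon|\to0$, and we assume throughout:

**(H)** Either $d=2$ and $N=3$; or $d=2$ and $\max c_k\le4\min c_k$; or $d\ge3$ and all $c_k$ are equal.

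For $N=3$, any surface tensions satisfying the strict triangle inequality have the form $\gamma c_{ij}$. The concentrations, energies and fluxes converge for every weak solution with well-prepared data. No assumption is made on the limit of the energy at positive times.

We obtain no convergence rate. We also do not treat contact with $\partial\Omega$, points where four phases meet, or free energies with a general interaction matrix.

### Relative energies for degenerate systems

Our starting point is the uniqueness proof of Assenmacher, Bruell and Lienstromberg [4] for a fourth-order two-phase thin-film system. They write the relative energy of two solutions as the sum of their energies minus a cross term that is linear in each solution. Its evolution then follows from the energy law and the divergence form alone. The dissipative terms combine into squares, and the mismatch of the mobilities is bounded by the relative energy.

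The solutions in [4] are positive, whereas our mobility degenerates throughout the bulk. We replace the gradient of the second solution by extensions $\xi_k$ of the limiting normals and study
$$E_{\rm rel}=E_\varepsilon(u)-\sum_k\int_\Omega\xi_k\cdot\nabla u_k\,dx,$$
where $E_\varepsilon$ is the interfacial energy. Three further ingredients are needed.

* The conditions (1.3) allow all limiting fluxes to be generated by one smooth antisymmetric matrix field. This lets us complete the square in the dissipation.
* The functional $E_{\rm rel}$ has no evident sign. We show that it is coercive up to an error that vanishes with $\varepsilon$, without analysing the profile at a junction.
* The defect of equipartition of energy enters to first order. We control it by the degenerate dissipation.

### Related results

Weak solutions of degenerate Cahn–Hilliard systems were constructed by Elliott and Garcke [10]. The weights in (1.1) follow Boyer and Lapuerta [8]. The formal limit for two components is due to Cahn, Elliott and Novick-Cohen [9], and its sensitivity to the potential is discussed by Lee, Münch and Süli [19]. Short-time existence for surface diffusion with triple junctions is proved in [15] in the plane, and by Garcke and Gößwein [14] for double bubbles in higher dimensions. For two components and constant mobility, Alikakos, Bates and Chen [2] proved convergence to the Mullins–Sekerka flow. We know of no earlier rigorous derivation of (1.2)–(1.3) from a phase-field system.

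The closest rigorous results are two. Fischer and Marveggio [13], building on [12], prove convergence of the vectorial Allen–Cahn equation to multiphase mean curvature flow for a special class of potentials. Kroemer and Laux [17] prove stability of two-phase surface diffusion in the plane, at the sharp-interface level, using divergence-free velocities.

Several of our tools have known ancestors. The fields $\xi_k$ are paired calibrations in the sense of Lawlor and Morgan [18], in the time-dependent form of [11, 16]. Lemma 4.1 adapts the lower bound of Baldo [5]. The role of equipartition in the presence of a divergence-free velocity appears in [1]. Lemma 4.2 is an integral relative of Modica's gradient bound [21] and of the inequalities of Bernis [7]. Lemma A.1 is a weighted form of an inequality of Lions and Villani [20]. For numerical work on (1.1) see [6].

### Outline of the paper

Section 2 fixes the notions of solution. In Section 3 we calibrate smooth solutions of the limit problem. Section 4 contains the coercivity and equipartition estimates. The relative energy inequality and the convergence theorem are proved in Section 5. The appendix contains two technical lemmas and the existence of weak solutions.

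## 2. Setting

We write $\langle u,v\rangle=\sum_kc_ku_kv_k$ and $|u|_c^2=\langle u,u\rangle$, also when the entries are vectors or matrices. Unmarked integrals are over $\Omega$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. Quotients are set to zero where the denominator vanishes. Recall that $\nabla u_k=0$ almost everywhere on $\{u_k=0\}$.

### 2.1. Weak solutions

Set
$$W(u)=\frac12\sum_kc_ku_k(1-u_k),\qquad E_\varepsilon(u)=\int\frac\varepsilon2|\nabla u|_c^2+\frac{W(u)}\varepsilon,\qquad E_{\varepsilon,\tau}(u)=E_\varepsilon(u)+\frac\tau\varepsilon\sum_k\int u_k\ln u_k.$$

**Definition 2.1.** A weak solution of (1.1) with datum $u_0\in H^1(\Omega;\mathbb G)$ consists of a $\mathbb G$-valued function
$$u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2),\qquad u(0)=u_0,$$
and fluxes $J_k=\sqrt{u_k/\varepsilon}\,F_k$ with $F_k\in L^2((0,T)\times\Omega;\mathbb R^d)$, such that:

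(i) $\frac d{dt}\int u_k\varphi=-\int J_k\cdot\nabla\varphi$ for all $\varphi\in H^1(\Omega)$.

(ii) For almost every $t$ and all $\eta\in C_c^\infty(\Omega;\mathbb R^{N\times d})$,
$$\varepsilon\sum_k\int J_k\cdot\eta_k=\int\varepsilon\langle\Delta u,\operatorname{div}(M\eta)\rangle-\frac1\varepsilon\langle\nabla u,M\eta\rangle+\frac\tau\varepsilon\sum_k\nabla u_k\cdot\eta_k.\tag{2.1}$$

(iii) $E_{\varepsilon,\tau}(u(t))+\int_0^t\|F\|^2\,dt'\le E_{\varepsilon,\tau}(u_0)$ for all $t\in[0,T]$.

Such solutions exist for every datum (Proposition A.3). Taking all $\eta_k$ equal in (2.1) gives $\sum_kJ_k=0$.

We call a compactly supported field $Y=(Y_1,\dots,Y_N)$ *admissible* if $\sum_kY_k=0$, $Y_k/\sqrt{u_k}\in L^4$, $\operatorname{div}Y_k\in L^2$, and both $Y_k$ and $\operatorname{div}Y_k$ vanish almost everywhere on $\{u_k=0\}$. By Lemmas A.1 and A.2, for almost every $t$ we have $\nabla u_k/\sqrt{u_k}\in L^4_{\rm loc}$, and every admissible $Y$ satisfies

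$$\sqrt\varepsilon\sum_k\int\frac{F_k\cdot Y_k}{\sqrt{u_k}}=\int\varepsilon\langle\Delta u,\operatorname{div}Y\rangle-\frac1\varepsilon\langle\nabla u,Y\rangle+\frac\tau\varepsilon\sum_k\frac{\nabla u_k\cdot Y_k}{u_k}.\tag{2.2}$$

All coordinates of $u\in\mathbb G$ except a largest one are at most $CW(u)$. Hence, for $\alpha>0$,

$$\sum_ky_k=0\ \text{ and }\ |y_k|\le u_k^\alpha\quad\Longrightarrow\quad|y|\le CW(u)^\alpha.\tag{2.3}$$

Let $\varepsilon\le1/2$. Use $-s\ln s\le1-s$ for the largest coordinate and $-s\ln s\le s|\ln\varepsilon|+\varepsilon$ for the others. This gives

$$0\le E_\varepsilon-E_{\varepsilon,\tau}\le C\tau|\ln\varepsilon|(1+E_\varepsilon).\tag{2.4}$$

From now on $E_\varepsilon(u_0)\le E_*$, and $\tau|\ln\varepsilon|$ is so small that the factor in (2.4) is at most $1/2$. Then (iii) yields

$$\sup_tE_\varepsilon(u(t))+\int_0^T\|F\|^2dt\le C,\qquad\text{and so}\quad\int W\le C\varepsilon,\quad\int\sqrt W\,|\nabla u|\le C.\tag{2.5}$$

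Constants may depend on $\Omega$, the $c_k$, $E_*$ and the limit evolution, but never on $\varepsilon$ or $\tau$.

### 2.2. Smooth clusters

A *smooth cluster* is a family $\chi(t)=(\chi_1,\dots,\chi_N)(t)$, $t\in[0,T]$, of indicator functions of a partition of $\Omega$ with the following properties.

* The closed interfaces $\Gamma_{ij}(t)$ lie in a fixed compact subset of $\Omega$.
* Near each point, a smooth $t$-preserving diffeomorphism maps the partition to a stationary one. The latter consists of a single phase, of two half-spaces, or of three $120^\circ$ sectors times $\mathbb R^{d-2}$, with different pieces belonging to different phases.

The energy of a cluster is $E(\chi)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(\Gamma_{ij})$. We fix a smooth cluster that solves (1.2)–(1.3).

### 2.3. The edges of the simplex

On $[0,1]$ define
$$a(r)=\sqrt{r(1-r)},\qquad\psi(r)=\frac1\gamma\int_0^ra,\qquad f(r)=\int_0^r\arcsin(2s-1)\,ds.$$
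Then $\psi(r)+\psi(1-r)=1$, and

$$f''=\frac1a,\qquad f(0)=f(1)=0,\qquad f'(1)=-f'(0)=\frac\pi2,\qquad\int_0^1f=-\frac\gamma2.\tag{2.6}$$

For a pair $i\ne j$, usually suppressed in the notation, set
$$w=1-u_i-u_j,\qquad r=u_i+\frac{c_j}{c_{ij}}w,\qquad p(r)=re_i+(1-r)e_j,\qquad z=u-p(r),\qquad a=a(r).$$
Then $\langle z,e_i-e_j\rangle=0$, and $|z|_c$ is comparable to $w$.

Fix $\delta_0>0$ so small that $|z|_c<3\delta_0a^2$ implies $w\le a^2/4$, and that $|u-e_m|_c\le2\delta_0$ implies $u_m>1/2$. On $\{|z|_c<3\delta_0a^2\}$ we have
$$u_i\ge\tfrac34r,\qquad u_j\ge\tfrac34(1-r),\qquad C^{-1}a^2\le W\le Ca^2.$$
There $u_i,u_j$ are the two largest coordinates, so these sets are disjoint for different edges. Define the *cones*
$$U_{ij}=\{u\in\mathbb G;\ |z|_c<\delta_0a^2\}.$$

Let $\kappa$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\kappa_{ij}(u)=\kappa\big(|z|_c/(\delta_0a^2)\big),\qquad\kappa_m(u)=\kappa\big(|u-e_m|_c/\delta_0\big).$$
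Write $D$ for derivatives in $u$. Since $|D^n\kappa_{ij}|\le Ca^{-2n}$,

$$|\vartheta^{(n)}|\le Ca^{\alpha-2n}\ \ (n\le n_0)\quad\Longrightarrow\quad|D^n(\kappa_{ij}\vartheta(r))|\le CW^{\alpha/2-n}\ \ (n\le n_0).\tag{2.7}$$

Multiplying $\vartheta$ by $1-\kappa(a^2/\delta)$ gives smooth approximations with the same bounds. Chain rules and integrations by parts involving such functions are justified by this approximation and dominated convergence.

Finally, let
$$\hat u=u-\sum_{i<j}\kappa_{ij}z_{ij},\qquad\Psi_k(u)=\frac{\psi(\hat u_k)}{\sum_l\psi(\hat u_l)}.$$
The map $u\mapsto\hat u\in\mathbb G$ is Lipschitz, satisfies $\hat u_k\le\frac43u_k$, and equals $p(r)$ on $U_{ij}$. Together with (2.3), this gives

$$
\begin{gathered}
\sum_k\Psi_k=1,\qquad|D\Psi_k|^2+|u_k-\Psi_k|\le C\min\{u_k,W\},\\
\Psi=\psi(r)e_i+(1-\psi(r))e_j\quad\text{on }U_{ij}.
\end{gathered}\tag{2.8}
$$

## 3. Calibration of smooth clusters

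In this section we extend the normals and fluxes of the cluster to all of $\Omega$.

To a smooth antisymmetric matrix field $A$ we associate the velocity $B$ with components $B_\beta=-\sum_\alpha\partial_\alpha A_{\alpha\beta}$. Antisymmetry gives

$$\operatorname{div}B=0,\qquad\operatorname{div}(A\nabla\varphi)=-B\cdot\nabla\varphi,\qquad\operatorname{div}_\Gamma(A\nu)=-B\cdot\nu.\tag{3.1}$$

The last identity holds on any hypersurface. It is the second one for the signed distance $\varphi$, because $A\nabla\varphi$ is tangent to the level sets.

Let $S$ be the symmetric part of $\nabla B$, let $D_t=\partial_t+B\cdot\nabla$, and let $(\nabla B)^T\xi$ have the components $\partial_\alpha B\cdot\xi$. For vector fields $\xi_1,\dots,\xi_N$ we set
$$\xi_{ij}=\frac{\xi_i-\xi_j}{\sigma_{ij}},\qquad\rho_{ij}=\sqrt{1-|\xi_{ij}|^2},\qquad\Pi_k=-\operatorname{div}\xi_k,$$
$$\beta_{ij}=\xi_{ij}\cdot S\xi_{ij},\qquad\lambda_{ij}=\xi_{ij}\cdot\nabla(\Pi_i-\Pi_j),\qquad\mathcal N_{ij}=D_t\xi_{ij}+(\nabla B)^T\xi_{ij}-\beta_{ij}\xi_{ij}.$$

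**Proposition 3.1 (Calibration).** *There are a smooth antisymmetric field $A$ and vector fields $\xi_k,b_k\in C^{3,1}$, all compactly supported in $[0,T]\times\Omega$, such that $|\xi_{ij}|\le1$ and*

$$\xi_{ij}=\nu_{ij},\qquad A\nu_{ij}=\gamma\sigma_{ij}\nabla_\Gamma H_{ij},\qquad B\cdot\nu_{ij}=V_{ij}\qquad\text{on }\Gamma_{ij}.\tag{3.2}$$

*Moreover, for all $i\neq j$ and everywhere in $[0,T]\times\Omega$,*

$$|\mathcal N_{ij}|\le C\rho_{ij},\qquad|\xi_{ij}\cdot\mathcal N_{ij}|\le C\rho_{ij}^2,\tag{3.3}$$
$$|\nabla(\Pi_i-\Pi_j)-\gamma^{-1}A\xi_{ij}-\lambda_{ij}\xi_{ij}|\le C\rho_{ij},\tag{3.4}$$
$$|b_i\cdot\xi_{ij}-\beta_{ij}|\le C\rho_{ij}.\tag{3.5}$$

*Proof.* We construct $A$ and the $\xi_k$ near each point of space-time and glue them with a smooth partition of unity. Away from the interfaces they are zero. Near an interior point of $\Gamma_{ij}$, let $s$ be the signed distance with $\nabla s=\nu_{ij}$, and let $\mathbf j$ extend $\gamma\sigma_{ij}\nabla_\Gamma H_{ij}$. Take
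$$A=\mathbf j\otimes\nabla s-\nabla s\otimes\mathbf j,\qquad\xi_i=\gamma c_i(1-s^2)\nabla s,\qquad\xi_j=-\gamma c_j(1-s^2)\nabla s,$$
and $\xi_k=0$ for the other phases.

**Geometry near a junction.** Consider a point of the junction $\Sigma$ of phases $i,j,k$. Label $\Gamma_{ij},\Gamma_{jk},\Gamma_{ki}$ by $n=1,2,3$. Extend them smoothly beyond $\Sigma$, and let $s_n$ be the signed distances. By (1.3), the three normals are pairwise independent, and

$$\sum_n\sigma_n\nu_n=\sum_n\sigma_n\mathbf t_n=0,\qquad\sum_n\sigma_nV_n=0\qquad\text{on }\Sigma.\tag{3.6}$$

Thus $s_1,s_2$ can serve as two of the local coordinates. We use two extension facts.

(a) *If smooth fields $y_1,y_2,y_3$ sum to zero on $\Sigma$, then $y_n$ can be changed off $\Gamma_n$ so that they sum to zero everywhere.* Indeed, their sum has the form $s_1y_1'+s_2y_2'$.

(b) *If $f_n$ is smooth on $\Gamma_n$, and $f_1=f_2=f_3$ and $\sum_n\sigma_n\partial_{\mathbf t_n}f_n=0$ on $\Sigma$, then the $f_n$ have a common smooth extension.* To see this, extend each $f_n$ smoothly. The function $\bar f=f_1(0,s_2,\cdot)+f_2(s_1,0,\cdot)-f_1(0,0,\cdot)$ extends $f_1$ and $f_2$. By (3.6), $f_3-\bar f$ vanishes along $\Gamma_3$ to second order at $\Sigma$. It is therefore a smooth multiple of $s_1s_2$ on $\Gamma_3$, and we add this multiple to $\bar f$.

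Applying (a) to $\sigma_n\nabla s_n$ gives fields $m_n$ with sum zero. They span a smooth field of planes $\mathcal P$, which contains $\nu_n$ along $\Gamma_n$. Identify $\mathcal P$ with $\mathbb C$ by a smooth orthonormal frame $(\mathbf e_1,\mathbf e_2)$, oriented so that $\mathbf t_n=\mathrm i\nu_n$ on $\Sigma$.

**The matrix $A$.** On $\Gamma_n$, decompose
$$\mathbf j_n:=\gamma\sigma_n\nabla_\Gamma H_n=\alpha_n\,\mathrm i\nu_n+\mathbf j_n^\perp,\qquad\mathbf j_n^\perp\in\mathcal P^\perp.$$
On $\Sigma$ we have $\sum_n\sigma_n\mathbf j_n^\perp=\gamma\nabla_\Sigma\sum_n\sigma_n^2H_n=0$. This is trivial for $d=2$. For $d\ge3$ it follows from (H) and the second condition in (1.3).

By (a) and projection onto $\mathcal P^\perp$, the $\sigma_n\mathbf j_n^\perp$ have extensions $y_n\in\mathcal P^\perp$ with sum zero. Define a matrix $A'$ by $A'm_n=y_n$ and $A'=0$ on $\mathcal P^\perp$. For a smooth function $\alpha$, put
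$$A=\alpha\,\mathrm i+A'-A'^T,$$
where $\mathrm i$ acts as zero on $\mathcal P^\perp$. Then $\mathbf j_n-A\nu_n=(\alpha_n-\alpha)\,\mathrm i\nu_n$ on $\Gamma_n$.

By the third condition in (1.3), the $\alpha_n$ agree on $\Sigma$. First take any $\alpha$ with this common value on $\Sigma$. Taking the surface divergence and using (1.2) and (3.1) gives
$$-V_n+B\cdot\nu_n=\partial_{\mathbf t_n}(\alpha_n-\alpha)\quad\text{on }\Sigma.$$
Hence $\sum_n\sigma_n\partial_{\mathbf t_n}\alpha_n=0$ by (3.6). By (b) we may now choose $\alpha=\alpha_n$ on all of $\Gamma_n$.

The resulting identity $A\nu_n=\mathbf j_n$ survives the gluing. By (3.1), the glued field satisfies $B\cdot\nu_{ij}=V_{ij}$. In particular, $D_t$ is tangent to the space-time interfaces.

**The fields $\xi_k$.** Let $\ell_n=\pm s_{n+1}$, with indices modulo 3 and the sign chosen so that $\Gamma_n=\{s_n=0,\ \ell_n\ge0\}$. Set
$$L_n=1-s_n^2-(\ell_n)_-^4.$$
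Each $L_m$ is smooth on each $\Gamma_n$, because $\ell_m$ does not change sign there.

Let $z_1,z_2,z_3\in\mathbb C$ be the sides of the triangle with $|z_n|=\sigma_nL_n$, $\sum_nz_n=0$ and $z_1>0$, oriented like the triangle with sides $\sigma_n\nu_n$. They depend smoothly on $L$. Define $\varphi_n$ on $\Gamma_n$ by $e^{\mathrm i\varphi_n}z_n=\sigma_n\nu_n$, with branches that agree on $\Sigma$. Since $\nabla L=0$ on $\Sigma$, we have there
$$\partial_{\mathbf t_n}\varphi_n=\mathbf t_n\cdot\partial_{\mathbf t_n}\nu_n-\mathbf e_2\cdot\partial_{\mathbf t_n}\mathbf e_1=-H_n-\operatorname{div}_\Sigma\nu_n-\mathbf e_2\cdot\partial_{\mathbf t_n}\mathbf e_1.$$
The sum with weights $\sigma_n$ vanishes by (1.3) and (3.6). So (b) provides a common extension $\varphi$.

Define $\xi_i,\xi_j,\xi_k$ by
$$\xi_i-\xi_j=e^{\mathrm i\varphi}z_1,\qquad\xi_j-\xi_k=e^{\mathrm i\varphi}z_2,\qquad c_{jk}\xi_i+c_{ki}\xi_j+c_{ij}\xi_k=0,$$
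and let $\xi_l=0$ for every other phase $l$. On $\Sigma$, the origin is the incentre of the triangle with vertices $\xi_i,\xi_j,\xi_k$. If there is another phase $l$, then (H) gives
$$|\xi_i|^2=\gamma^2\Big(c_i^2+\frac{c_ic_jc_k}{c_i+c_j+c_k}\Big)\le\gamma^2(c_i^2+2c_ic_l)<\sigma_{il}^2,$$
and likewise for $j$ and $k$.

Thus, on small neighbourhoods and for every pair, each local construction satisfies $\xi_{ij}=\nu_{ij}$ on $\Gamma_{ij}$ and $|\xi_{ij}|<1$ elsewhere. Both properties survive the gluing.

**The estimates.** Off $\Gamma_{ij}$ we have $\rho_{ij}>0$. By compactness it suffices to prove the estimates near a point of $\Gamma_{ij}$. We drop the indices, and set $\mathsf d=|s|$ near an interior point and $\mathsf d=|s|+\ell_-^2$ near a junction. Taylor's theorem shows:

$$\text{every }C^{1,1}\text{ function that vanishes on }\Gamma_{ij}\text{ is }O(\mathsf d).\tag{3.7}$$

In particular, different choices of $s$ and $\ell$ give comparable functions $\mathsf d$.

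We have $D_ts=O(\mathsf d)$ and $D_t\ell=O(|s|+|\ell|)$. So each local field $\xi^\alpha$ satisfies $1-|\xi^\alpha|^2\simeq\mathsf d^2$ and $D_t|\xi^\alpha|^2=O(\mathsf d^2)$. For the glued field $\xi=\sum_\alpha\eta_\alpha\xi^\alpha$,
$$1-|\xi|^2=\sum_\alpha\eta_\alpha(1-|\xi^\alpha|^2)+\frac12\sum_{\alpha,\alpha'}\eta_\alpha\eta_{\alpha'}|\xi^\alpha-\xi^{\alpha'}|^2.$$
By (3.7), $\xi^\alpha-\xi^{\alpha'}$ and $D_t(\xi^\alpha-\xi^{\alpha'})$ are $O(\mathsf d)$. Hence $\rho\simeq\mathsf d$, and
$$\xi\cdot\mathcal N=\tfrac12D_t|\xi|^2+\beta\rho^2=O(\rho^2).$$
On $\Gamma_{ij}$, the vector $D_t\xi+(\nabla B)^T\xi=\nabla D_ts$ is normal. So $\mathcal N=0$ there, and (3.7) completes the proof of (3.3).

Since $|\xi|$ is maximal on $\Gamma_{ij}$, we have $\Pi_i-\Pi_j=\sigma_{ij}H_{ij}$ there. Thus (3.4) follows from (3.2) and (3.7).

Finally, at each point the vectors $\xi_{ij}$ of unit length, for fixed $i$, are linearly independent. Solve $b_i\cdot\xi_{ij}=\beta_{ij}$ locally for these $j$, and take $b_i=0$ if there are none. Gluing gives (3.5). ∎

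## 4. Coercivity and equipartition of energy

We now identify what the relative energy controls. Let $G=\varepsilon\nabla u$. At points where $u\in U_{ij}$, write $\xi,\rho,\beta$ for $\xi_{ij},\rho_{ij},\beta_{ij}$, and set
$$g=\varepsilon\nabla r,\qquad G^\perp=\varepsilon\nabla z,\qquad R=G-a(e_i-e_j)\otimes\xi.$$
Then $|R|_c^2=c_{ij}|g-a\xi|^2+|G^\perp|_c^2$. Define
$$\mathfrak e=\begin{cases}|R|^2+\rho^2a^2+w&\text{if }u\in U_{ij},\\|G|^2+W&\text{if }u\text{ lies in no cone,}\end{cases}\qquad\quad Q=\frac1\varepsilon\int\mathfrak e.$$
Note that $\mathfrak e\le C(|G|^2+W)$ everywhere. The relative energy is
$$E_{\rm rel}=E_\varepsilon(u)-\sum_k\int\xi_k\cdot\nabla u_k=E_\varepsilon(u)-\sum_k\int\Pi_ku_k.$$

**Lemma 4.1 (Asymptotic coercivity).** *There is $c_0>0$ with the following property. For each $\bar E$ there is $\omega(\varepsilon)\ge0$, with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, such that*
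$$c_0Q\le E_{\rm rel}+\omega(\varepsilon)$$
*for all $t\in[0,T]$ and all $u\in H^1(\Omega;\mathbb G)$ with $E_\varepsilon(u)\le\bar E$.*

*Proof.* Let $a_k=a(u_k)$ and $\phi_{ij}(u)=\gamma(c_i\psi(u_i)-c_j\psi(u_j))$. Then $\phi_{ij}(e_i)-\phi_{ij}(e_j)=\sigma_{ij}$. Completing squares gives
$$
\begin{aligned}
|G|_c^2+2W-2\varepsilon\xi_{ij}\cdot\nabla\phi_{ij}(u)={}&c_i\big(|G_i-a_i\xi_{ij}|^2+\rho_{ij}^2a_i^2\big)+c_j\big(|G_j+a_j\xi_{ij}|^2+\rho_{ij}^2a_j^2\big)\\
&+\sum_{k\ne i,j}c_k\big(|G_k|^2+a_k^2\big).
\end{aligned}
$$
We always have $\sum_{k\ne i,j}a_k^2\ge w(1-w)$.

If $u\in U_{ij}$, then $|a_i-a|,|a_j-a|\le\sqrt w$ and $w\le1/16$. So the right-hand side controls $\mathfrak e$.

If $u\notin U_{ij}$, then $u_iu_j\le a^2\le Cw$ and $u_iu_j\le1-w$. Hence $W\le C\sum_{k\ne i,j}a_k^2$, and the right-hand side controls $|G|^2+W$.

Consequently, for some $c_0>0$ and all pairs $i\ne j$,

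$$\mathfrak m:=\varepsilon^{-1}\big(\tfrac12|G|_c^2+W-c_0\mathfrak e\big)\ge\max\{0,\ \xi_{ij}\cdot\nabla\phi_{ij}(u)\}.\tag{4.1}$$

It remains to show that $\liminf(E_{\rm rel}-c_0Q)\ge0$ along any sequence $\varepsilon_n\to0$, $t_n\to t$, $u_n$ with bounded energy. The functions $\psi(u_{n,k})$ are bounded in $BV$. So, along a subsequence, $u_n\to\hat\chi\in BV(\Omega;\{e_1,\dots,e_N\})$ in $L^1$, and $\mathfrak m_n\,dx$ converges weakly-$*$ to a measure $\mathfrak m_\infty\ge0$.

By the structure theorem for partitions of finite perimeter [3, Section 4.4], there are disjoint rectifiable sets $I_{ij}$, $i<j$, with unit normals $\hat\nu_{ij}$, such that for every function $\phi$
$$\nabla\phi(\hat\chi)=\sum_{i<j}\big(\phi(e_i)-\phi(e_j)\big)\hat\nu_{ij}\,\mathcal H^{d-1}|_{I_{ij}}.$$
By (4.1), $\mathfrak m_\infty\ge\xi_{ij}(t)\cdot\nabla\phi_{ij}(\hat\chi)$. Restricting this inequality to $I_{ij}$ and summing gives
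$$\liminf_n\int\mathfrak m_n\ge\sum_{i<j}\int_{I_{ij}}(\xi_i-\xi_j)\cdot\hat\nu_{ij}\,d\mathcal H^{d-1}=\sum_k\int\Pi_k(t)\hat\chi_k=\lim_n\sum_k\int\Pi_k(t_n)u_{n,k}.\qquad∎$$

For the rest of this section, $u$ is a weak solution at a time when $u(t)\in H^2$ and (2.2) holds. In the cones, $|G|\le|R|+C\sqrt W$. We can therefore fix $L_0$ such that $|G|^2\le C\mathfrak e$ wherever $|G|_c^2>L_0W$.

**Lemma 4.2 (Steep gradients).** *For $\zeta\in C_c^\infty(\Omega;[0,1])$,*
$$\frac1\varepsilon\int_{\{|G|_c^2>2L_0W\}}\zeta^2\frac{|G|^3}{\sqrt W}\le C_\zeta\big(Q+\varepsilon^4\|F\|^2\big).$$

*Proof.* Set
$$P=|G|_c^2-L_0W,\qquad h=\min\{P_+,1\},\qquad\mathcal U=\{0<P<1\},$$
$$\mathsf H_k=\varepsilon^2\nabla^2u_k,\qquad\mathsf v=\sum_kc_k\mathsf H_kG_k.$$
Then $\varepsilon\nabla h=1_{\mathcal U}(2\mathsf v+O(|G|))$, and $G$ is bounded on $\mathcal U$. Define
$$I_1=\int\zeta^2\big(h|\mathsf H|_c^2+1_{\mathcal U}|\mathsf v|^2\big),\qquad I_2=\int_{\{P>0\}}|G|^2\le C\varepsilon Q.$$

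The field $Y=\zeta^2hG$ lies in $H^1$ and is admissible. Since $\int\Delta u_k\operatorname{div}Y_k=\int\nabla^2u_k:\nabla Y_k$, equation (2.2) multiplied by $\varepsilon^2$ reads
$$\varepsilon^{5/2}\sum_k\int\zeta^2h\frac{F_k\cdot G_k}{\sqrt{u_k}}=\int\zeta^2h|\mathsf H|_c^2+\mathsf v\cdot\varepsilon\nabla(\zeta^2h)+\zeta^2h\Big(\tau\sum_k\frac{|G_k|^2}{u_k}-|G|_c^2\Big).$$
The term containing $\tau$ is nonnegative. Young's inequality gives

$$I_1\le C\varepsilon^{5/2}\|F\|\Big(\sum_k\int\zeta^2h^2\frac{|G_k|^2}{u_k}\Big)^{1/2}+CI_2.\tag{4.2}$$

Next let $\tilde h=h(1+1/|G|_c)$. Since $h\le|G|_c^2$ and $|\mathsf v|\le C|\mathsf H||G|$, we have $\tilde h\in H^1$ and
$$h\le\tilde h\le2\sqrt h,\qquad|G|\,|\varepsilon\nabla\tilde h|\le C1_{\mathcal U}(|\mathsf v|+|G|)+C\sqrt h\,|\mathsf H|.$$
Lemma A.1 with the weight $\zeta\tilde h$ therefore yields
$$I_0:=\sum_k\int\zeta^2\tilde h^2\frac{|G_k|^4}{u_k^2}\le C(I_1+I_2).$$
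The sum in (4.2) is at most $I_0+CI_2$. It follows that $I_0\le C(\varepsilon^5\|F\|^2+I_2)$.

On $\{|G|_c^2>2L_0W\}$ we have $\tilde h\ge\frac12\min\{|G|_c,1\}$. Also $|G|^4/W^2\le C\sum_k|G_k|^4/u_k^2$ by (2.3). On this set, the integrand of $I_0$ thus controls $\zeta^2|G|^3/\sqrt W$. ∎

We abbreviate $\mathcal R=Q+\tau+\varepsilon(1+\|F\|^2)$. The weighted defect of equipartition is
$$q=\frac1{2\varepsilon}\sum_{i<j}\int_{\{u\in U_{ij}\}}c_{ij}\beta_{ij}\,(|g|^2-a^2).$$
The Cauchy–Schwarz inequality gives only $|q|\le C\sqrt Q$, which is too weak for Gronwall's lemma.

**Lemma 4.3 (Equipartition).** *We have $|q|\le C\mathcal R$.*

*Proof.* Call a function $\theta$ on $\mathbb G$ *elementary* if it has one of the forms

1. $\kappa_m(u)$ or $\kappa_m(u)|u-e_m|_c^2$;
2. $\kappa_{ij}(u)\vartheta(r)$, where $\vartheta\in C^\infty(0,1)$ and $|\vartheta^{(n)}|\le Ca^{5-2n}$ for $n\le4$.

Write $\theta_{ij}(r)=\theta(p(r))$ for its restriction to an edge. We first prove that, for elementary $\theta$ and $b\in C_c^2(\Omega;\mathbb R^d)$,

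$$\frac1{2\varepsilon}\sum_{i<j}\int_{\{u\in U_{ij}\}}a\,\theta_{ij}'''(r)\,(b\cdot\xi_{ij})\,(|g|^2-a^2)=O(\mathcal R).\tag{4.3}$$

**A cubic identity.** By (2.7), $|D^2\theta|\le C$, $|D^3\theta|\le CW^{-1/2}$ and $|D^4\theta|\le CW^{-3/2}$. Let $v$ be the gradient of $\theta$ within the hyperplane $\{\sum_ku_k=1\}$, with respect to $\langle\cdot,\cdot\rangle$.

In case 1, $v=h_0(u)(u-e_m)$, with $h_0$ smooth and supported in $\{u_m>1/2\}$. In case 2, $v=O(a^3)(e_i-e_j)+O(a)z$, so that $|v_k|\le C\sqrt W\,u_k$. In both cases $|v_k|\le C\min\{u_k,W\}$. Hence $Y_k=v_k(u)b$ is admissible.

We insert $Y$ into (2.2), multiply by $\varepsilon$, and write $\partial_b=b\cdot\nabla$. The left-hand side is $O(\varepsilon^2\|F\|)$ by (2.5).

The temperature term is $\tau\int\sum_k(v_k/u_k)\partial_bu_k$. In case 2 its integrand is $O(\sqrt W|\nabla u|)$. In case 1 the integrand is
$$-h_0(u)\,\partial_bu_m/u_m=-h_0(e_m)\,u_m\partial_bu_m+O(W|\nabla u|),$$
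and the first part can be integrated by parts. So the temperature term is $O(\tau)$.

Finally, two integrations by parts give
$$\int\langle\Delta u,\operatorname{div}Y\rangle=-\frac12\sum_\alpha\int D^3\theta[\partial_\alpha u,\partial_\alpha u,\partial_bu]+O\big(1+\|\nabla u\|^2\big).$$
This is legitimate because $|\nabla u|^3/\sqrt W\in L^1_{\rm loc}$.

We also subtract a null Lagrangian. Set
$$\Phi_{ij}=\tfrac12\big(a^2\theta_{ij}''-(a^2)'\theta_{ij}'\big),\qquad\Phi=\sum_{i<j}\kappa_{ij}\Phi_{ij}(r).$$
Then $\Phi_{ij}'=\frac12a^2\theta_{ij}'''+\theta_{ij}'=O(a)$, and $\Phi_{ij}$ vanishes at both ends. Hence $|\Phi|\le CW$, $|D\Phi|\le C\sqrt W$, and $\int\partial_b\Phi(u)=O(\varepsilon)$.

With $G^\alpha=\varepsilon\partial_\alpha u$ and
$$\mathfrak t=\frac12\sum_\alpha D^3\theta[G^\alpha,G^\alpha,Gb]+D(\theta-\Phi)[Gb],$$
we have shown that $\varepsilon^{-1}\int\mathfrak t=O(\mathcal R)$.

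**Pointwise reduction.** We always have $|\mathfrak t|\le C(|G|^3/\sqrt W+\sqrt W|G|)$. By Lemma 4.2, the set $\{|G|_c^2>2L_0W\}$ contributes $O(\mathcal R)$ to $\varepsilon^{-1}\int\mathfrak t$ and to the left-hand side of (4.3). On the rest, $|G|\le C\sqrt W$. So $\mathfrak t=O(\mathfrak e)$ if $u$ lies in no cone.

Let $u\in U_{ij}$ and $|G|\le Ca$. Evaluating the derivatives of $\theta$ at $p(r)$ instead of $u$ changes $\mathfrak t$ by at most $Cw(a^{-3}|G|^3+|G|)\le Cw$.

In the cone, $\theta$ is a function of $r$ and $|z|_c^2$. So at $p(r)$ all terms odd in $G^\perp$ vanish. The terms quadratic in $G^\perp$ are $O(|G^\perp|^2)$. Therefore
$$\mathfrak t=\tfrac12\theta_{ij}'''(r)\,(|g|^2-a^2)\,b\cdot g+O(\mathfrak e).$$
Moreover,

$$\big||g|^2-a^2\big|\le C\big(|R|^2+a|R|+\rho^2a^2\big).\tag{4.4}$$

Since $|\theta_{ij}'''|\le C/a$ and $|R|\le Ca$, replacing $b\cdot g$ by $a\,b\cdot\xi$ costs $O(\mathfrak e)$. This proves (4.3).

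**Choice of the test functions.** We construct a finite sum $\Theta$ of products $\theta(u)b(t,x)$, with $\theta$ elementary, such that on every edge

$$a\,\xi_{ij}\cdot\partial_r^3\Theta(p(r))=c_{ij}\beta_{ij}+O(\rho_{ij}).\tag{4.5}$$

The lemma then follows from (4.3) and (4.4). Start with
$$\Theta^0=\sum_m\kappa_m(u)\Big(\frac\pi4|u-e_m|_c^2\,b_m-\frac12S\xi_m\Big).$$
On the edge $ij$, set $k_0=\kappa_j\circ p$, $k_1=\kappa_i\circ p$ and
$$\vartheta_0=\Big(\frac\pi4(1-r)^2-\frac\gamma2\Big)k_1-\frac\pi4r^2k_0.$$
Use (3.5) and $\xi_{ij}\cdot S(\xi_i-\xi_j)=\gamma c_{ij}\beta_{ij}$. This gives
$$\xi_{ij}\cdot\Theta^0(p(r))=c_{ij}\beta_{ij}\vartheta_0-\tfrac12(\xi_{ij}\cdot S\xi_j)(k_0+k_1)+O(\rho_{ij}),$$
where the error bound also holds for the derivatives in $r$.

By (2.6), both $\int_0^rf-\vartheta_0$ and $k_0+k_1-1$ vanish with their first two derivatives at $r=0,1$, and they satisfy the bounds of case 2. Since $f''=1/a$, the function
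$$\Theta=\Theta^0+\sum_{i<j}\kappa_{ij}(u)\Big[c_{ij}\beta_{ij}\Big(\int_0^rf-\vartheta_0\Big)+\frac12(\xi_{ij}\cdot S\xi_j)(k_0+k_1-1)\Big]\xi_{ij}$$
satisfies (4.5). ∎

## 5. Convergence to surface diffusion

We now compare the flux $J_k$ with $A\nabla\Psi_k$, where $\Psi_k=\Psi_k(u)$. Set
$$X_k=\sqrt{\varepsilon/u_k}\,A\nabla\Psi_k,\qquad K=F-X,\qquad\mathcal J_k=J_k-A\nabla\Psi_k=\sqrt{u_k/\varepsilon}\,K_k.$$
By (2.3), (2.5) and (2.8),

$$\sum_k\sqrt{u_k}\,K_k=0,\qquad\|X\|+\|\nabla\Psi\|_{L^1}\le C,\qquad\|\mathcal J\|_{L^1}\le C\|K\|.\tag{5.1}$$

**Proposition 5.1 (Relative energy inequality).** *Every weak solution satisfies*
$$\sup_{[0,T]}|E_{\rm rel}|+\int_0^T\|K\|^2dt\le C\big(|E_{\rm rel}(0)|+\omega(\varepsilon)+\varepsilon+\tau|\ln\varepsilon|\big).$$

*Proof.* Let $Z_k=\sqrt{u_k/\varepsilon}\,\nabla\Pi_k$. The cross term in $E_{\rm rel}$ is linear in $u$. So Definition 2.1(i), (iii) and (2.4) give

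$$E_{\rm rel}(t)\le E_{\rm rel}(0)+C\tau|\ln\varepsilon|+\int_0^t\!\!\int\Big(-|F|^2+F\cdot Z-\sum_ku_k\partial_t\Pi_k\Big).\tag{5.2}$$

**The transport term.** Replacing $u_k$ by $\Psi_k$ in the last term costs $O(\varepsilon)$. Since $\operatorname{div}B=0$, we have $D_t\Pi_k=\operatorname{div}\mathcal T_k$ with $\mathcal T_k=(\xi_k\cdot\nabla)B-D_t\xi_k$. By (3.1),
$$-\sum_k\int\Psi_k\partial_t\Pi_k=\sum_k\int\mathcal T_k\cdot\nabla\Psi_k-\int X\cdot Z.$$
If $u\in U_{ij}$, then by (2.8)
$$\varepsilon\sum_k\mathcal T_k\cdot\nabla\Psi_k=c_{ij}\,a\,g\cdot(2S\xi-\beta\xi-\mathcal N_{ij}).$$
By (3.3), $a\,g\cdot\mathcal N_{ij}=O(\mathfrak e)$. For the remaining part we use the identity
$$a\,g\cdot(2S\xi-\beta\xi)=g\cdot Sg-\frac\beta2(|g|^2-a^2)-(g-a\xi)\cdot S(g-a\xi)+\frac\beta2\big(|g-a\xi|^2+\rho^2a^2\big).$$
Its last two terms are $O(\mathfrak e)$. By orthogonality, $c_{ij}\,g\cdot Sg=\sum_kc_kG_k\cdot SG_k+O(|G^\perp|^2)$.

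Outside the cones, both $\varepsilon\mathcal T_k\cdot\nabla\Psi_k$ and $G_k\cdot SG_k$ are $O(\mathfrak e)$. Hence

$$-\sum_k\int u_k\partial_t\Pi_k=\varepsilon\sum_kc_k\int\nabla u_k\cdot S\nabla u_k-\int X\cdot Z-q+O(Q+\varepsilon).\tag{5.3}$$

**Completing the square.** Let $Y_k=A\nabla\Psi_k-(u_k-\Psi_k)B$. Then $\operatorname{div}Y_k=-B\cdot\nabla u_k$, and $Y$ is admissible by (2.8). For smooth $\phi$,
$$\int\nabla\phi(u_k)\cdot Y_k=\int\phi(u_k)\,B\cdot\nabla u_k=0.$$
Take $\phi(s)=s$, and then $\phi(s)=\ln(s+\delta)$ with $\delta\to0$. This shows that the last two terms in (2.2) vanish. Since $|u_k-\Psi_k|\le C\sqrt{u_kW}$, what remains is
$$\int F\cdot X+O(\varepsilon\|F\|)=-\varepsilon\int\langle\Delta u,B\cdot\nabla u\rangle=\varepsilon\sum_kc_k\int\nabla u_k\cdot S\nabla u_k.$$
Combine this with (5.3) and Lemma 4.3. The spatial integral in (5.2) becomes

$$-\int(F-X)\cdot(F-Z)+O(\mathcal R)=-\|K\|^2+\int K\cdot(Z-X)+O(\mathcal R).\tag{5.4}$$

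**The normal flux.** The difference $Z-X$ is not small, because of the term $\lambda_{ij}\xi_{ij}$ in (3.4). We show that this part is negligible after integration in time. Define
$$\Lambda(t,x,u)=\sum_{i<j}\lambda_{ij}(t,x)\Big[\kappa_{ij}(u)\Big(f(r)+\frac\pi2a^2\Big)-\frac\pi2u_iu_j\Big],$$
and let $\Lambda_k,\Lambda_{kl}$ be its partial derivatives in $u$. By (2.6) and (2.7), $\Lambda$, $\Lambda_k$ and their first derivatives in $(t,x)$ are bounded, and $|\Lambda_{kl}|\le CW^{-1/2}$.

Set $\tilde Z_k=\sqrt{u_k/\varepsilon}\sum_l\Lambda_{kl}G_l$. Then
$$K\cdot\tilde Z=\varepsilon\sum_k\mathcal J_k\cdot\nabla[\Lambda_k(t,x,u)]+O(\varepsilon|\mathcal J|).$$
By the chain rule for Definition 2.1(i), and by (3.1),
$$\sum_k\int\mathcal J_k\cdot\nabla[\Lambda_k]=-\frac d{dt}\int\Lambda+\int\partial_t\Lambda-\sum_k\int\Lambda_k\,B\cdot\nabla\Psi_k.$$
The singularity of $\Lambda_{kl}$ is harmless here, since $|J|\le C\sqrt{W/\varepsilon}\,|F|$ and $|\nabla\Psi|\le C\sqrt W|\nabla u|$. With (5.1) we conclude that

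$$\int_0^t\!\!\int K\cdot\tilde Z=O(\varepsilon).\tag{5.5}$$

**The remaining mismatch.** We claim that

$$|K\cdot(Z-\tilde Z-X)|\le C|K|\sqrt{\mathfrak e/\varepsilon}.\tag{5.6}$$

Put $y_k=\nabla\Pi_k-\sum_l\Lambda_{kl}G_l-\varepsilon A\nabla\Psi_k/u_k$, and let $u_i$ be a largest coordinate. By (5.1),
$$\sqrt\varepsilon\,K\cdot(Z-\tilde Z-X)=\sum_{k\ne i}K_k\cdot\sqrt{u_k}\,(y_k-y_i).$$
For $k\ne i$ we have $u_k\le CW$, and hence $\sqrt{u_k}\,|y_k-y_i|\le C(\sqrt W+|G|)$. This proves (5.6) outside the cones.

Let $u\in U_{ij}$. For $k\ne i,j$ we have $\nabla\Psi_k=0$ and $u_k\le w\le a^2$. Thus
$$\sqrt{u_k}\,|y_k-y_i|\le C\sqrt w\,(1+|G|/a)\le C(\sqrt w+|R|).$$
It remains to treat $k=j$. In the cone, $\Lambda$ is a function of $r$ plus a quadratic polynomial in $u$, and it equals $\lambda_{ij}f(r)$ on the edge. Therefore
$$\sum_l(\Lambda_{il}-\Lambda_{jl})G_l=\lambda_{ij}\,g/a+O(|G^\perp|).$$
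Also $1/u_i+1/u_j=a^{-2}+O(wa^{-4})$. We obtain
$$y_i-y_j=\nabla(\Pi_i-\Pi_j)-(\lambda_{ij}+\gamma^{-1}A)\frac ga+O\Big(|G^\perp|+\frac{w|g|}{a^3}\Big).$$
Since $\sqrt{u_j}\le Ca$, estimate (3.4) gives $\sqrt{u_j}\,|y_i-y_j|\le C(\rho a+|R|+\sqrt w)$. This proves (5.6).

**Conclusion.** Insert (5.4)–(5.6) into (5.2), and use Young's inequality and (2.5):
$$E_{\rm rel}(t)+\frac12\int_0^t\|K\|^2dt'\le E_{\rm rel}(0)+C(\varepsilon+\tau|\ln\varepsilon|)+C\int_0^tQ\,dt'.$$
By Lemma 4.1, $0\le c_0Q\le E_{\rm rel}+\omega(\varepsilon)$. Gronwall's lemma, applied to $E_{\rm rel}+\omega(\varepsilon)$, finishes the proof. ∎

We can now prove the main result.

**Theorem 5.2 (Sharp-interface limit).** *Assume* (H)*, and let $\chi$ be a smooth cluster that solves* (1.2)–(1.3) *on $[0,T]$. Let $\tau=\tau(\varepsilon)\ge0$ satisfy $\tau|\ln\varepsilon|\to0$. Let $(u^\varepsilon,J^\varepsilon)$ be any weak solutions of* (1.1) *such that*

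$$u_0^\varepsilon\to\chi(0)\ \text{ in }L^1(\Omega),\qquad E_\varepsilon(u_0^\varepsilon)\to E(\chi(0)).\tag{5.7}$$

*Then, as $\varepsilon\to0$,*
$$\sup_{t\in[0,T]}\Big(\|u^\varepsilon(t)-\chi(t)\|_{L^1}+\big|E_\varepsilon(u^\varepsilon(t))-E(\chi(t))\big|\Big)\longrightarrow0.$$
*Moreover, in the sense of distributions on $(0,T)\times\Omega$,*
$$J_i^\varepsilon\longrightarrow\gamma\sum_{j\ne i}\sigma_{ij}\nabla_\Gamma H_{ij}\,\mathcal H^{d-1}|_{\Gamma_{ij}(t)}.$$

*Proof.* By (3.2), $\sum_k\int\Pi_k\chi_k=E(\chi)$. Hence

$$E_{\rm rel}=E_\varepsilon(u^\varepsilon)-E(\chi)-\sum_k\int\Pi_k(u_k^\varepsilon-\chi_k).\tag{5.8}$$

So $E_{\rm rel}(0)\to0$ by (5.7). Proposition 5.1 and (5.1) show that $E_{\rm rel}\to0$ uniformly in time, and that $\mathcal J\to0$ in $L^2(0,T;L^1)$.

Fix $\delta>0$. Let $\varphi_k$ be a smooth solution of $D_t\varphi_k=0$ with $\|\varphi_k(0)-\chi_k(0)\|_{L^1}\le\delta$. By (3.2), the volume-preserving flow of $B$ transports the partition. So $\int\varphi_k\chi_k$ and $\|\varphi_k-\chi_k\|_{L^1}$ are constant in time. By (2.8) and (3.1),
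$$\frac d{dt}\int\varphi_ku_k^\varepsilon=-\int(u_k^\varepsilon B+J_k^\varepsilon)\cdot\nabla\varphi_k=-\int\mathcal J_k\cdot\nabla\varphi_k+O(\varepsilon\|\nabla\varphi_k\|_\infty).$$
Thus $\int\varphi_k(\chi_k-u_k^\varepsilon)\to0$ uniformly in time. Since $u^\varepsilon$ takes values in $\mathbb G$,
$$\sum_k\|u_k^\varepsilon-\chi_k\|_{L^1}=2\sum_k\int\chi_k(\chi_k-u_k^\varepsilon)\le2N\delta+2\sum_k\int\varphi_k(\chi_k-u_k^\varepsilon).$$
Letting $\varepsilon\to0$ and then $\delta\to0$ proves the convergence in $L^1$. The energies converge by (5.8).

Finally, $J_i^\varepsilon=\mathcal J_i+A\nabla\Psi_i(u^\varepsilon)\to A\nabla\chi_i$. By (3.2), this is the asserted limit. ∎

**Remark 5.3.** Data satisfying (5.7) exist. Let $s_k$ be the signed distance to the boundary of phase $k$ within $\Omega$, positive inside the phase. Let $\bar u(y)=\frac12(1+\sin y)$ for $|y|\le\pi/2$, extended by constants. Take
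$$u_{0,k}^\varepsilon=\frac{\bar u(s_k/\varepsilon)}{\sum_l\bar u(s_l/\varepsilon)}.$$
Outside a $C\varepsilon$-neighbourhood of the junctions, this is the optimal two-phase profile. That neighbourhood has volume $O(\varepsilon^2)$ and therefore carries energy $O(\varepsilon)$.

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $v\in H^2(\Omega)$ with $0\le v\le1$. Let $h\in H^1\cap L^\infty$ have compact support, with $|\nabla h||\nabla v|\in L^2$. Then*
$$\int h^2\frac{|\nabla v|^4}{v^2}\le C\int h^2|\nabla^2v|^2+|\nabla h|^2|\nabla v|^2.$$

*Proof.* By the Gagliardo–Nirenberg inequality, $\nabla v\in L^4$. So $h^2|\nabla v|^2\nabla v/(v+\delta)$ lies in $W^{1,1}$, and its divergence has integral zero. This gives
$$\int h^2\frac{|\nabla v|^4}{(v+\delta)^2}\le C\int|h|\frac{|\nabla v|^2}{v+\delta}\big(|h||\nabla^2v|+|\nabla h||\nabla v|\big).$$
Apply the Cauchy–Schwarz inequality and let $\delta\to0$. ∎

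**Lemma A.2.** *For almost every $t$, identity* (2.2) *holds for all admissible $Y$.*

*Proof.* Since $\nabla u\in L^4$, mollification extends (2.1) to compactly supported $\eta\in L^4$ with $\operatorname{div}\eta_k\in L^2$. Take $\eta_k=Y_k/(u_k+\delta)$ and put $Y_k^\delta=u_k\eta_k$. Then $(M\eta)_k=Y_k^\delta-u_k\sum_lY_l^\delta$, and
$$\operatorname{div}Y_k^\delta=\frac{u_k}{u_k+\delta}\operatorname{div}Y_k+\frac{\delta u_k}{(u_k+\delta)^2}\,\frac{\nabla u_k}{\sqrt{u_k}}\cdot\frac{Y_k}{\sqrt{u_k}}.$$
By Lemma A.1 and dominated convergence, $Y^\delta\to Y$ in $L^4$ and $\operatorname{div}Y^\delta\to\operatorname{div}Y$ in $L^2$. Since $\sum_lY_l=0$, the field $M\eta$ converges to $Y$ in the same sense. The remaining two terms in (2.1) converge by dominated convergence. ∎

**Proposition A.3.** *For every $u_0\in H^1(\Omega;\mathbb G)$ and $T>0$ there is a weak solution.*

*Proof.* We follow the construction of Elliott and Garcke [10], with $\varepsilon$ fixed. For $0<\delta<1$, let
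$$l(s)=\min\{\max\{s,\delta\},1\},\qquad M_{ij}^\delta=l(u_i)\delta_{ij}-\frac{l(u_i)l(u_j)}{\sum_kl(u_k)}.$$
Define $h_\delta\ge0$ by $h_\delta''=1/l$ and $h_\delta(1)=h_\delta'(1)=0$. In (1.1), replace $M$ by $M^\delta$ and $\ln$ by $h_\delta'$, and cut off the potential $s(1-s)/2$ smoothly outside $[-1,2]$.

The matrix $M^\delta$ is bounded, annihilates $(1,\dots,1)$, and is uniformly positive on the orthogonal complement. Galerkin approximations with Neumann eigenfunctions preserve $\sum_ku_k=1$ and satisfy the energy identity. This bounds $u$ in $L^\infty H^1$, the differences $\mu_i-\mu_j$ in $L^2H^1$, and $\partial_tu$ in $L^2(H^1)'$.

Their limit $u^\delta$ solves the regularised system and lies in $L^2H^3$ by elliptic regularity. It satisfies the energy inequality with dissipation $\|F^\delta\|^2$, where $F_k^\delta=\sqrt{\varepsilon/l(u_k^\delta)}\,J_k^\delta$.

Since $\sum_iM_{ij}^\delta\nabla u_i/l(u_i)=\nabla u_j$, testing with $h_\delta'(u_k^\delta)$ gives
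$$\frac d{dt}\sum_k\int h_\delta(u_k^\delta)+\int|\Delta u^\delta|_c^2\le C_\varepsilon\|\nabla u^\delta\|^2.$$
So $u^\delta$ is bounded in $L^2H^2$, and $\|(u_k^\delta)_-\|^2\le C_\varepsilon\delta$.

By the Aubin–Lions lemma, a subsequence converges in $C([0,T];L^2)\cap L^2H^1$ to a $\mathbb G$-valued function $u$, and $F^\delta\rightharpoonup F$ in $L^2$. Moreover $M^\delta(u^\delta)\to M(u)$ in $L^2H^1$, because $\nabla u_k=0$ almost everywhere on $\{u_k\in\{0,1\}\}$. This gives (i) and (ii).

Property (iii) follows by lower semicontinuity, since $h_\delta(s)$ increases to $s\ln s-s+1$ on $[0,1]$. ∎

**MSC (2020):** 35K55, 35K65, 35B25, 53E40, 82C26.

**Keywords:** Cahn–Hilliard system, degenerate mobility, surface diffusion, triple junction, sharp-interface limit, relative energy.

## References

[1] H. Abels, J. Fischer and M. Moser. Approximation of classical two-phase flows of viscous incompressible fluids by a Navier–Stokes/Allen–Cahn system. *Arch. Ration. Mech. Anal.* **248**, 2024.

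[2] N. D. Alikakos, P. W. Bates and X. Chen. Convergence of the Cahn–Hilliard equation to the Hele-Shaw model. *Arch. Ration. Mech. Anal.* **128**, 1994.

[3] L. Ambrosio, N. Fusco and D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford University Press, 2000.

[4] O. Assenmacher, G. Bruell and C. Lienstromberg. Non-Newtonian two-phase thin-film problem: Local existence, uniqueness, and stability. arXiv preprint, 2021.

[5] S. Baldo. Minimal interface criterion for phase transitions in mixtures of Cahn–Hilliard fluids. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **7**, 1990.

[6] J. W. Barrett, J. F. Blowey and H. Garcke. On fully practical finite element approximations of degenerate Cahn–Hilliard systems. *M2AN Math. Model. Numer. Anal.* **35**, 2001.

[7] F. Bernis. Integral inequalities with applications to nonlinear degenerate parabolic equations. In *Nonlinear Problems in Applied Mathematics*, SIAM, 1996.

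[8] F. Boyer and C. Lapuerta. Study of a three component Cahn–Hilliard flow model. *M2AN Math. Model. Numer. Anal.* **40**, 2006.

[9] J. W. Cahn, C. M. Elliott and A. Novick-Cohen. The Cahn–Hilliard equation with a concentration dependent mobility: motion by minus the Laplacian of the mean curvature. *European J. Appl. Math.* **7**, 1996.

[10] C. M. Elliott and H. Garcke. Diffusional phase transitions in multicomponent systems with a concentration dependent mobility matrix. *Physica D* **109**, 1997.

[11] J. Fischer, S. Hensel, T. Laux and T. M. Simon. The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

[12] J. Fischer, T. Laux and T. M. Simon. Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies. *SIAM J. Math. Anal.* **52**, 2020.

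[13] J. Fischer and A. Marveggio. Quantitative convergence of the vectorial Allen–Cahn equation towards multiphase mean curvature flow. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **41**, 2024.

[14] H. Garcke and M. Gößwein. On the surface diffusion flow with triple junctions in higher space dimensions. *Geom. Flows* **5**, 2020.

[15] H. Garcke and A. Novick-Cohen. A singular limit for a system of degenerate Cahn–Hilliard equations. *Adv. Differential Equations* **5**, 2000.

[16] S. Hensel and T. Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. *Interfaces Free Bound.* **25**, 2023.

[17] M. Kroemer and T. Laux. A uniqueness and stability principle for surface diffusion. arXiv:2212.12487.

[18] G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. *Pacific J. Math.* **166**, 1994.

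[19] A. A. Lee, A. Münch and E. Süli. Sharp-interface limits of the Cahn–Hilliard equation with degenerate mobility. *SIAM J. Appl. Math.* **76**, 2016.

[20] P.-L. Lions and C. Villani. Régularité optimale de racines carrées. *C. R. Acad. Sci. Paris Sér. I* **321**, 1995.

[21] L. Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. *Comm. Pure Appl. Math.* **38**, 1985.
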